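\documentclass[10pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\thesection}{\Roman{section}}
\renewcommand{\thesubsection}{\Alph{subsection}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\lip}{\operatorname{Lip}}
\newcommand{\step}[2]{\medskip\noindent{\bf Step \##1. #2.}}

\title{Linear recurrence of maximizing measures\\
for typical smooth functions on hyperbolic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the maximization of ergodic averages of a $C^r$ function on a
hyperbolic set of an arbitrary $C^1$ diffeomorphism. In every dimension and for
every finite $r$, we prove that the maximizing measure of a prevalent function
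is carried by a periodic orbit, or by a linearly recurrent subshift with
rational frequencies. This establishes, for these systems, the conjecture that
typical maximizing measures have low complexity, with the smallest order of
complexity that an infinite subshift can have. It follows that orbits of period
at most $N$ are optimal up to an error exponentially small in $N$. The proof
combines a convexity estimate with an entropy inequality on Rauzy graphs. We do
not exclude the non-periodic alternative, and an example shows where the method
stops.
\end{abstract}

\section{Introduction}

This note deals with the maximization of long-run averages along the orbits of
a uniformly hyperbolic system. Our aim is to determine how complicated the
optimal regime can be when the function to be averaged is smooth and typical.

Let $X$ be a closed connected Riemannian manifold of dimension $D$, with
distance $d$ and diameter at most $1$. Let $T$ be a $C^1$ diffeomorphism of $X$
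and let $\Lambda$ be a nonempty compact, locally maximal hyperbolic set. For
instance, $\Lambda=X$ if $T$ is Anosov, or $\Lambda$ is the nonwandering set if
$T$ satisfies Axiom~A. For a continuous function $f$ we put
\[
\beta(f)=\max_\nu\int f\,d\nu ,
\]
where $\nu$ ranges over the $T$-invariant probability measures on $\Lambda$. A
measure attaining the maximum is called \emph{maximizing}.

A subset of $C^r(X)$ is \emph{prevalent} \cite{HSY} if it contains a Borel set
$S$ for which there is a compactly supported probability $\mathbb P$ on $C^r(X)$
with $\mathbb P(g: f+g\in S)=1$ for every $f$. A subshift is \emph{linearly
recurrent} \cite{DHS} if there is a constant $C$ such that each of its words of
length at least $Cn$ contains all its words of length $n$.

If $\Lambda$ is a horseshoe and $f$ is locally constant, the problem amounts to
finding a cycle of maximal mean weight in a finite graph. An orbit that follows
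such a cycle visits the whole of it in bounded time. The next result says that a
typical smooth function is not far from this situation: optimal orbits visit the
whole support, up to a precision $\epsilon$, in time $O(\log(1/\epsilon))$.

\begin{theorem}\label{thm:main}
For every integer $r\geq1$ there are a constant $K=K(T,\Lambda,r)$ and a
prevalent set $\mathcal S_r\subset C^r(X)$ with the following properties. Each
$f\in\mathcal S_r$ has a unique maximizing measure $\mu$. Its support $M$
satisfies, for all large $N$,
\begin{equation}\label{eq:main}
(\forall x,y\in M)\qquad \min_{1\le i\le N}d(T^ix,y)\le e^{-N/K}.
\end{equation}
Moreover, one of the following holds:
\begin{itemize}
\item $M$ is a periodic orbit;
\item $(M,T)$ is topologically conjugate to an infinite linearly recurrent
subshift, it factors onto an infinite odometer, and every clopen subset of $M$
has rational measure.
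\end{itemize}
\end{theorem}

\begin{corollary}[Low periods are almost optimal]\label{cor:exp}
Let $\beta_N(f)$ be the largest average of $f$ over the periodic orbits of
$\Lambda$ with period at most $N$. For $f\in\mathcal S_r$,
\[
\beta(f)-\beta_N(f)=O\big(e^{-N/K}\big)\qquad (N\to\infty).
\]
\end{corollary}

A version for residual sets of functions, which includes $r=\infty$, is given in
Section~\ref{sec:qual}.

Theorem~\ref{thm:main} belongs to ergodic optimization, for which we refer to
the surveys \cite{Bochi,Jenkinson}. On the basis of numerical experiments, Hunt
and Ott \cite{HO} predicted that typical smooth functions of a chaotic system
are maximized by periodic orbits of low period. Yuan and Hunt \cite{YH}
formulated a topological version for Axiom~A and expanding maps. Bochi
\cite{Bochi} gathered such statements into the general conjecture that, for
chaotic dynamics and typical regular functions, maximizing measures have low
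complexity.

These questions are well understood in low regularity. Morris \cite{Morris08}
proved that the entropy vanishes for generic H\"older functions. Contreras
\cite{Contreras} obtained periodicity for generic Lipschitz functions over
expanding maps. Huang, Lian, Ma, Xu and Zhang \cite{HLMXZ} extended his theorem
to Axiom~A systems and to $C^1$ functions. After the work of Bochi and Zhang
\cite{BZ}, the prevalence of periodicity among Lipschitz functions on subshifts
of finite type was established very recently by Hao, Koval and Li \cite{HKL}.
In higher regularity a perturbation of height $\delta$ can no longer be localized
at scale $\delta$, and much less is known. Gao, Shen and Zhang \cite{GSZ} proved
typical periodicity in $C^r$, for all $r$, over real analytic expanding maps of
the circle. For a general hyperbolic diffeomorphism and $r\geq2$ we know of no
published bound on the complexity that is better than subexponential.

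The speed of convergence of $\beta_N$ has been studied for its own sake.
Bressaud and Quas \cite{BQ} showed that it is faster than any power of $N$. It is
not exponential for every H\"older function, see also \cite{CM}.
Corollary~\ref{cor:exp} shows that it is exponential for typical functions of any
finite smoothness.

We stress what is proved and what is not. Theorem~\ref{thm:main} settles the low
complexity conjecture for $C^r$ functions on hyperbolic sets, with no assumption
on the dimension, on the Lyapunov exponents or on the invariant foliations. By
the Morse--Hedlund theorem, any sublinear bound on the complexity would already
imply periodicity. We do \emph{not} prove the periodicity conjectures of
\cite{HO,YH}. What remains of the conjecture of Hunt and Ott, in the sense of
prevalence, is the second alternative of the theorem.

Several ingredients of the proof are borrowed. Step~\#1 is Liv\v sic's
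construction of a transfer function \cite{KH}, combined with Atkinson's
recurrence theorem \cite{Atkinson} as in the work of Ma\~n\'e \cite{Mane}.
Step~\#2 is a quantitative form of the convexity argument for typical uniqueness
\cite{Mane,Morris21}, close to the isolation lemmas of discrete optimization
\cite{BV}. Lemma~\ref{lem:BQ} is due to Bressaud and Quas \cite{BQ}. The main new
point is Proposition~\ref{prop:comb}. It says that if all cycles of the Rauzy
graph of order $Rn$ have the same statistics at order $n$, then the subshift is
linearly recurrent. This holds however large the constant $R$ is, so the loss due
to smoothness does no harm.

\section{Proof of Theorem \ref{thm:main}}

A \emph{closed $\delta$-chain} of length $N$ is a family $(x_i)_{i\in\Z/N\Z}$ of
points of $\Lambda$ with $d(Tx_i,x_{i+1})\le\delta$. Its \emph{empirical measure}
is the average of the Dirac masses at the $x_i$. A \emph{jump} is an index with
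$Tx_i\ne x_{i+1}$. We use the Wasserstein distance
\[
W(\nu,\nu')=\sup\Big\{\int\psi\,d\nu-\int\psi\,d\nu' : \lip\psi\le1\Big\}.
\]
Hyperbolicity enters only through two classical facts
\cite[Theorem 6.4.15 and Proposition 6.4.16]{KH}. There are $C_0\ge1$,
$\theta\in(0,1)$ and $\rho,\delta_0>0$, with $C_0\delta_0\le\rho$, such that:
\begin{itemize}
\item[(H1)] For every closed $\delta$-chain of length $N$ with
$\delta\le\delta_0$, there is $y\in\Lambda$ with $T^Ny=y$ and
$d(T^iy,x_i)\le C_0\delta$ for all $i$.
\item[(H2)] If $x,y\in\Lambda$ and $d(T^ix,T^iy)\le\rho$ for $0\le i\le n$, then
for these $i$,
\[
d(T^ix,T^iy)\le C_0\theta^{\min(i,n-i)}\big(d(x,y)+d(T^nx,T^ny)\big).
\]
\end{itemize}
In particular,
\begin{equation}\label{eq:expansive}
\max_{|i|\le n}d(T^ix,T^iy)\le\rho\quad\Longrightarrow\quad
d(x,y)\le2C_0\rho\,\theta^n .
\end{equation}
Let $L\ge2$ be a Lipschitz constant of $T$. The letter $C$ denotes constants that
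may change from line to line and may depend on $f$.

\step{1}{A transfer function on the support}

\begin{lemma}\label{lem:livsic}
Let $f$ be Lipschitz, $F=f-\beta(f)$ and $C_1=8C_0^2/(1-\theta)$.
\begin{itemize}
\item[(a)] A closed $\delta$-chain with $\delta\le\delta_0$ and at most two jumps
satisfies $\sum_iF(x_i)\le C_1(\lip f)\,\delta$.
\item[(b)] Let $M$ be the support of an ergodic maximizing measure $\mu$. There is
$u:M\to\R$ such that $F=u\circ T-u$ on $M$, and
$|u(x)-u(y)|\le C_1(\lip f)\,d(x,y)$ whenever $d(x,y)<\delta_0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $y$ be given by (H1). The chain consists of at most two orbit segments.
Applying (H2) to each of them gives $\sum_id(T^iy,x_i)\le C_1\delta$. On the other
hand $\sum_iF(T^iy)\le0$, since $y$ is periodic.

(b) Write $S_n(x)=\sum_{0\le i<n}F(T^ix)$. As $\int F\,d\mu=0$, Atkinson's theorem
\cite{Atkinson} states that, for every Borel set $U$ and every $\epsilon>0$, almost
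every $x\in U$ has infinitely many times $n$ with $T^nx\in U$ and
$|S_n(x)|<\epsilon$. Using a countable basis of open sets, we find $x\in M$ with
dense forward orbit and times $N_k\to\infty$ such that $T^{N_k}x\to x$ and
$S_{N_k}(x)\to0$. We write $S_n=S_n(x)$.

Let $0\le i<j$ be such that $\delta=d(T^ix,T^jx)<\delta_0$. By (a), applied to the
chain $T^ix,\dots,T^{j-1}x$, we have $S_j-S_i\le C_1(\lip f)\delta$. The
complementary chain
\[
T^jx,\dots,T^{N_k-1}x,\ x,\dots,T^{i-1}x
\]
has at most two jumps, of size at most $\delta+o(1)$ as $k\to\infty$. Hence
$S_{N_k}-(S_j-S_i)\le C_1(\lip f)(\delta+o(1))$. In the limit,
$|S_j-S_i|\le C_1(\lip f)\delta$. Thus $u(T^ix)=S_i$ is well defined and
uniformly continuous on the forward orbit of $x$. Its continuous extension to $M$
has the required properties.
\end{proof}

\step{2}{H\"older stability of the maximizer}
Let $\Delta_f(\delta)$ be the $W$-diameter of the set of invariant probability
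measures $\nu$ on $\Lambda$ such that $\int f\,d\nu\ge\beta(f)-\delta$. Put
$s=r+3D+3$, $\kappa=1/(2s)$ and
\[
\mathcal S_r=\Big\{f\in C^r(X):\ \sup_{\delta>0}\,
\delta^{-\kappa}\Delta_f(\delta)<\infty\Big\}.
\]
The quantity $\Delta_f(\delta)$ is nondecreasing in $\delta$ and upper
semicontinuous in $f$, so $\mathcal S_r$ is a Borel set.

\begin{lemma}\label{lem:prev}
The set $\mathcal S_r$ is prevalent.
\end{lemma}

\begin{proof}
For each $j\ge0$, take a smooth partition of unity $(\phi_{j,i})_i$ on $X$, made
of $O(2^{jD})$ nonnegative functions with supports of diameter at most $2^{-j}$
and with $C^r$ norms $O(2^{jr})$. Let
\[
g=\sum_{j,i}t_{j,i}\phi_{j,i},\qquad a_j=2^{-j(r+D+1)},
\]
where the $t_{j,i}$ are independent and uniform on $[-a_j,a_j]$. The series
converges in $C^r$, uniformly with respect to the coefficients. So the law
$\mathbb P$ of $g$ has compact support.

Fix $f\in C^r(X)$ and $\phi=\phi_{j,i}$. Freeze all coefficients except
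$t=t_{j,i}$, and let $B(t)=\beta(f+g)$, $t\in\R$. This function is convex and
$1$-Lipschitz. If $\int(f+g)\,d\nu\ge B(t)-\delta$, then
$B(t\pm h)\ge B(t)-\delta\pm h\int\phi\,d\nu$ for all $h>0$. Therefore the numbers
$\int\phi\,d\nu$, for all such $\nu$, lie in an interval of length
\[
\frac{B(t+h)+B(t-h)-2B(t)}{h}+\frac{2\delta}{h}.
\]
By the Lipschitz property, the integral of the first numerator over
$[-a_j,a_j]$ is at most $2h^2$. For $h=\sqrt{a_j\delta}$, the expected length is
thus at most $h/a_j+2\delta/h=3\sqrt{\delta/a_j}$.

A $1$-Lipschitz function that vanishes somewhere is uniformly $2^{-j}$-close to a
combination of the $\phi_{j,i}$ with coefficients in $[-1,1]$. Hence
\[
W(\nu,\nu')\le2^{1-j}+\sum_i\Big|\int\phi_{j,i}\,d\nu-\int\phi_{j,i}\,d\nu'\Big|.
\]
For $\delta=2^{-js}$ we have $\sqrt{\delta/a_j}=2^{-j(D+1)}$, so that
$\mathbb E\,\Delta_{f+g}(2^{-js})=O(2^{-j})$. It follows that
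$\sum_j2^{j/2}\Delta_{f+g}(2^{-js})$ is almost surely finite. By monotonicity in
$\delta$, this gives $f+g\in\mathcal S_r$ almost surely.
\end{proof}

From now on $f\in\mathcal S_r$. Since $\Delta_f(\delta)\to0$, the maximizing
measure $\mu$ is unique, hence ergodic. Let $M$ be its support.

\step{3}{Equidistribution of closed chains}

\begin{lemma}\label{lem:equi}
For $\delta<\delta_0$, the empirical measure $\nu$ of any closed $\delta$-chain in
$M$ satisfies $W(\nu,\mu)\le C\delta^\kappa$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:livsic}(b),
\[
\int f\,d\nu-\beta(f)=\frac1N\sum_i\big(u(Tx_i)-u(x_{i+1})\big)\ge-C\delta .
\]
The invariant measure $\nu'$ on the periodic orbit given by (H1) satisfies
$W(\nu,\nu')\le C_0\delta$. Consequently
\begin{equation}\label{eq:deficit}
\int f\,d\nu'\ge\beta(f)-C\delta ,
\end{equation}
and $W(\nu',\mu)\le\Delta_f(C\delta)\le C\delta^\kappa$.
\end{proof}

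\step{4}{The support has dimension zero}
We need the following lemma of Bressaud and Quas, whose short proof we recall.

\begin{lemma}[\cite{BQ}]\label{lem:BQ}
For each $n\geq 1$ there is a closed $2C_0\rho\theta^n$-chain in $M$ whose length
$N_n$ satisfies $N_n=e^{o(n)}$.
\end{lemma}

\begin{proof}
Divide $M$ into finitely many sets of diameter at most $\rho$. Let $P(k)$ be the
number of itineraries of length $k$ with respect to this partition. By
submultiplicativity, $k^{-1}\log P(k)$ converges to its infimum $h$. Take
$k=2n+1$. Form the directed graph whose vertices are the itineraries of length
$k$, with an edge $v\to v'$ when $vv'$ is an itinerary.

Suppose that this graph has no cycle of length at most $l$. Then a path with $l$
vertices has no repeated vertex. It is also determined by its set of vertices,
since a second ordering would contain a backward edge and create a cycle of length
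at most $l$. Hence
\[
e^{hkl}\le P(kl)\le\binom{P(k)}{l}\le\Big(\frac{eP(k)}{l}\Big)^l .
\]
So there is a cycle $(v_i)$ of length at most $1+eP(k)e^{-hk}=e^{o(n)}$.

Choose $y_i\in M$ with itinerary $v_iv_{i+1}$, and concatenate the segments
$T^ny_i,\dots,T^{n+k-1}y_i$. The points $T^{n+k}y_i$ and $T^ny_{i+1}$ are the
midpoints of two orbit segments with the same itinerary $v_{i+1}$. The size of the
jumps is therefore bounded by \eqref{eq:expansive}.
\end{proof}

Let $O_n$ be the set of points of this chain and $\nu_n$ its empirical measure.
For large $n$, Lemma~\ref{lem:equi} gives $W(\nu_n,\mu)\le C\theta^{\kappa n}$.
Every $y\in O_{n+1}$ then satisfies
\[
d(y,O_n)\le N_{n+1}\int d(\cdot,O_n)\,d\nu_{n+1}
\le N_{n+1}W(\nu_{n+1},\nu_n)\le\theta^{\kappa n/2}
\]
if $n$ is large enough. By summation, all the sets $O_m$ with $m\ge n$ lie within
distance $C\theta^{\kappa n/2}$ of $O_n$. Since $\nu_m\to\mu$, the same is true of
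$M$. We have shown that
\begin{equation}\label{eq:cover}
M\text{ is covered by }e^{o(n)}\text{ balls of radius }C\theta^{\kappa n/2}.
\end{equation}
The sum of the diameters of these balls tends to zero, so $M$ is totally
disconnected.

\step{5}{Exact frequencies on Rauzy graphs}
We can now partition $M$ into finitely many clopen sets of diameter at most
$\rho$, at mutual distance at least some $\gamma>0$. By \eqref{eq:expansive}, the
itinerary map is a topological conjugacy from $(M,T)$ onto a subshift, with which
we identify it. For a word $w$ of length $n$ of this subshift, let $[w]$ be the
set of points with itinerary $w$ at times $0,\dots,n-1$, and let
$\mu(w)=\mu([w])>0$. Let $p(n)$ be the number of such words.

Distinct cylinders of length $n$ are at distance at least $\gamma L^{-n}$. This has
two consequences. First, $p(n)=e^{o(n)}$ by \eqref{eq:cover}. Second, the indicator
of $[w]$ on $M$ extends to a function on $X$ with Lipschitz constant $L^n/\gamma$.

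The \emph{Rauzy graph} $\Gamma_m$ has the words of length $m$ as vertices. Each
word of length $m+1$ is an edge, from its prefix to its suffix. A \emph{cycle} is a
closed directed path, not necessarily simple. For $|w|\le m$, the
\emph{frequency} of $w$ in a cycle is the proportion of its vertices, counted with
multiplicity, that begin with $w$.

Fix an even integer $R\ge2$ such that $L\theta^{\kappa R/2}\le1/2$. It depends only
on $T$, $\Lambda$ and $r$.

\begin{lemma}\label{lem:freq}
There is $n_0$ such that
\begin{equation}\tag{F}\label{eq:F}
\begin{array}{c}
\text{for }n\ge n_0\text{ and }m\ge Rn,\text{ each word }w\text{ of length }n\\
\text{has frequency exactly }\mu(w)\text{ in every cycle of }\Gamma_m .
\end{array}
\end{equation}
\end{lemma}

\begin{proof}
Taking prefixes sends a cycle of $\Gamma_m$ to a cycle of $\Gamma_{Rn}$ with the
same frequencies, so we may assume $m=Rn$. A cycle of length $N$ spells an
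$N$-periodic sequence $(z_i)$ whose subwords of length $m+1$ are words of $M$. For
$i\in\Z/N\Z$, choose $x_i\in M$ with itinerary $z_{i+j}$ at the times $|j|\le m/2$.
By \eqref{eq:expansive}, these points form a closed $C\theta^{m/2}$-chain. The
frequency of $w$ is the empirical measure of $[w]$. By Lemma~\ref{lem:equi}, it
differs from $\mu(w)$ by at most
\[
CL^n\theta^{\kappa Rn/2}\le C2^{-n}.
\]

A simple cycle has length at most $p(Rn)$. Hence the frequencies of $w$ in two
simple cycles are either equal or at least $p(Rn)^{-2}=e^{-o(n)}$ apart. For large
$n$ they must all be equal.

Every nonnegative circulation of total mass one on a finite directed graph is a
convex combination of uniform measures on simple cycles. This applies to the
normalized edge counts of any cycle. It also applies to the weights that $\mu$
gives to the edges of $\Gamma_m$. So all cycles give $w$ the same frequency, and
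this frequency is $\mu(w)$.
\end{proof}

\step{6}{From exact frequencies to linear recurrence}
This step is purely combinatorial.

\begin{proposition}\label{prop:comb}
For every integer $R\ge2$ there is a constant $K_0=K_0(R)$ with the following
property. If a subshift carries an ergodic measure $\mu$ of full support that
satisfies \eqref{eq:F}, then, for all large $n$, we have $p(Rn)\le K_0n$ and each
word of length at least $K_0n$ contains all words of length $n$.
\end{proposition}

\begin{proof}
A finite subshift of this kind is one periodic orbit, and the claim is clear. We
assume that the subshift is infinite, so that $p(n)>n$ by the Morse--Hedlund
theorem. The graphs $\Gamma_m$ are strongly connected, by ergodicity. Let
\[
H(n)=-\sum_{|w|=n}\mu(w)\log\mu(w),
\]
which is nondecreasing in $n$, and let $\ell(n)$ be the length of the shortest
cycle of $\Gamma_n$. For $n\ge n_0$, the numbers $\mu(w)$ with $|w|=n$ are rational
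by \eqref{eq:F}. Let $q(n)$ be their least common denominator.

\smallskip
\emph{Comparison of these quantities.} We claim that, for $n\ge n_0$,
\begin{equation}\label{eq:chain}
e^{H(n)}\le p(n)\le q(n)\le\ell(Rn)\le e^{H(Rn)} .
\end{equation}
The first inequality is the usual bound on entropy. The second holds because each
$\mu(w)$ is at least $1/q(n)$. The third holds because, by \eqref{eq:F}, $q(n)$
divides the length of every cycle of $\Gamma_m$ when $m\ge Rn$. For the last one,
two occurrences of a word $v$ of length $m$ are at least $\ell(m)$ apart, so
$\mu(v)\le1/\ell(m)$.

\smallskip
\emph{Short paths are determined by their endpoints.} Let $n\ge n_0$, $m\ge Rn$ and
$\ell=\ell(n)$. Let $(v_0,\dots,v_\ell)$ and $(v'_0,\dots,v'_\ell)$ be paths of
$\Gamma_m$ with $v_0=v_0'$ and $v_\ell=v'_\ell$. We show that they coincide.

Let $w_i$ and $w_i'$ be the prefixes of length $n$ of $v_i$ and $v'_i$. Close both
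paths by the same path from $v_\ell$ to $v_0$, and apply \eqref{eq:F} to the two
cycles obtained. We find that $(w'_0,\dots,w'_{\ell-1})$ is a rearrangement of
$(w_0,\dots,w_{\ell-1})$. Both are paths of $\Gamma_n$, and $w_0=w'_0$. They have no
repeated vertex, by the definition of $\ell$. If they were different, the path
$(w'_i)$ would use an edge $w_j\to w_i$ with $1\le i<j\le\ell-1$. This would give a
cycle of $\Gamma_n$ of length $j-i+1<\ell$, which is impossible. Thus $w_i=w'_i$
for $i<\ell$. The word spelled by a path is determined by the first letters of
$v_0,\dots,v_{\ell-1}$ together with $v_\ell$, so the two paths coincide.

\smallskip
\emph{An entropy inequality.} Let $(V_i)$ be the stationary Markov chain on
$\Gamma_m$ in which $(V_0,V_1)$ is distributed according to the weights that $\mu$
gives to the edges. Write $\mathbf H$ for the Shannon entropy of random variables.
By the previous paragraph,
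\[
\ell\,\big(H(m+1)-H(m)\big)=\mathbf H(V_1,\dots,V_\ell\mid V_0)
=\mathbf H(V_\ell\mid V_0).
\]
All cycle lengths of $\Gamma_m$ are multiples of $q(n)$. So there is a map $\tau$
from its vertices to $\Z/q(n)\Z$ that increases by one along each edge. By
stationarity, $\tau(V_\ell)$ is uniformly distributed. It is also a function of
$V_0$. Therefore
\[
\mathbf H(V_\ell\mid V_0)\le\mathbf H\big(V_\ell\mid\tau(V_\ell)\big)
=H(m)-\log q(n)\le H(m)-H(n).
\]
We obtain, for all $n\ge n_0$ and $m\ge Rn$,
\begin{equation}\label{eq:entropy}
H(m+1)-H(n)\le\Big(1+\frac1{\ell(n)}\Big)\big(H(m)-H(n)\big).
\end{equation}

\smallskip
\emph{Iteration over scales.} Put
\[
b_k=H(R^k)-k\log R,\qquad d_k=H(R^{k+1})-H(R^k)\ge0 .
\]
All indices below are taken large enough for \eqref{eq:chain} and
\eqref{eq:entropy} to apply. By \eqref{eq:chain},
\[
e^{H(R^k)}\ge\ell(R^k)\ge p(R^{k-1})\ge R^{k-1}\max\big(1,e^{b_{k-1}}\big).
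\]
In particular $b_k\ge-\log R$. Iterating \eqref{eq:entropy} with $n=R^k$ and
$R^{k+1}\le m<R^{k+2}$ gives $d_k+d_{k+1}\le d_k\exp(R^{k+2}/\ell(R^k))$, whence
\[
d_{k+1}\le d_k\Big(\exp\big(R^3\min(1,e^{-b_{k-1}})\big)-1\Big).
\]
Let $Q=e^{R^3}$ and $A=\log(3R^3)$. Since $e^{1/3}-1<1/2$, we have
\begin{equation}\label{eq:rec}
d_{k+1}\le Qd_k\ \text{ always},\qquad
d_{k+1}\le d_k/2\ \text{ if }b_{k-1}\ge A .
\end{equation}

If $b_k\ge A$ for all large $k$, then $\sum d_k<\infty$, so $H$ is bounded and
$b_k\to-\infty$, a contradiction. Hence $b_j<A$ for infinitely many $j$. Given a
large $k$, let $j\le k$ be the last such index. Then
\[
d_{j-1}=b_j-b_{j-1}+\log R\le A':=A+2\log R .
\]
By \eqref{eq:rec}, each of $d_j,d_{j+1},d_{j+2}$ is at most $Q^3A'$, and
$d_{i+1}\le d_i/2$ for $j+2\le i\le k-2$. It follows that
\[
b_k\le b_j+\sum_{j\le i<k}d_i\le A'':=A+4Q^3A' .
\]

For large $n$, choose $k$ with $R^{k-1}<n\le R^k$. Then \eqref{eq:chain} yields
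\[
p(Rn)\le p(R^{k+1})\le e^{H(R^{k+2})}\le e^{A''}R^3n .
\]
A word of length $Rn+p(Rn)$ traces a path with $p(Rn)$ edges in $\Gamma_{Rn}$. This
path contains a cycle, so by \eqref{eq:F} the word contains every word of length
$n$. We may take $K_0=R+e^{A''}R^3$.
\end{proof}

\step{7}{Conclusion}
By Lemma~\ref{lem:freq} and Proposition~\ref{prop:comb}, the subshift $M$ is
linearly recurrent, hence minimal. Let $x,y\in M$, let $N$ be large, and let $n$ be
the largest integer with $K_0(2n+1)\le N$. The itinerary of $x$ at times
$1,\dots,N$ contains the itinerary of $y$ at times $-n,\dots,n$. By
\eqref{eq:expansive}, $d(T^ix,y)\le2C_0\rho\theta^n$ for some $1\le i\le N$. This
proves \eqref{eq:main} with $K=3K_0/\log(1/\theta)$.

Clopen sets are finite unions of shifted cylinders, so they have rational measure
by \eqref{eq:F}. Suppose finally that $M$ is infinite. Then $q(n)$ divides
$q(n+1)$, and $q(n)\to\infty$ by \eqref{eq:chain}. The maps $\tau$ of Step~\#6 give
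continuous maps $\tau_n:M\to\Z/q(n)\Z$ with $\tau_n\circ T=\tau_n+1$. Normalize them
to vanish at one given point. They are then compatible on its orbit, hence
everywhere, and they define a factor map onto the odometer
$\varprojlim\Z/q(n)\Z$. This completes the proof of Theorem~\ref{thm:main}.\qed

\section{Qualitative properties of the optimal regime}\label{sec:qual}

\subsection{Approximation by periodic orbits}

\begin{proof}[Proof of Corollary \ref{cor:exp}]
Apply \eqref{eq:main} with $y=x$. It gives a closed $e^{-N/K}$-chain
$x,Tx,\dots,T^{i-1}x$ in $M$, with $i\le N$. The conclusion follows from
\eqref{eq:deficit}.
\end{proof}

The exponential order cannot be improved without proving periodicity.

\begin{proposition}
Let $f\in\mathcal S_r$. If $M$ is infinite, then $\beta(f)-\beta_N(f)\ge e^{-CN}$
for some $C$ and all large $N$.
\end{proposition}

\begin{proof}
There are more than $N$ cylinders of length $N$, at mutual distance at least
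$\gamma L^{-N}$. Each has measure at least $1/q(N)$, and
$q(N)\le\ell(RN)\le p(RN)\le K_0N$. Let $\nu$ be the invariant measure of a periodic
orbit $O$ of period at most $N$. One of these cylinders is at distance at least
$\gamma L^{-N}/2$ from $O$. Hence
\[
\frac{\gamma L^{-N}}{2K_0N}\le\int d(\cdot,O)\,d\mu\le W(\nu,\mu)
\le C\Big(\beta(f)-\int f\,d\nu\Big)^{\kappa}.\qedhere
\]
\end{proof}

\subsection{Rational rotation numbers}

\begin{proposition}
Let $\varphi:\Lambda\to\R/\Z$ and $\psi:\Lambda\to\R$ be continuous, with
$\psi=\varphi\circ T-\varphi$ modulo $1$. For $f\in\mathcal S_r$, the number
$\int\psi\,d\mu$ is rational.
\end{proposition}

\begin{proof}
As $M$ is compact and totally disconnected, $\varphi$ has a continuous lift
$\tilde\varphi:M\to\R$. The function $\psi-\tilde\varphi\circ T+\tilde\varphi$ is
continuous on $M$, takes integer values, and has the same integral as $\psi$. Its
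level sets are clopen, so they have rational measure.
\end{proof}

For example, if $T$ is a diffeomorphism of a torus homotopic to the identity, the
maximizing measure of a prevalent function on $\Lambda$ has a rational rotation
vector. Note also that the odometer factor prevents $\mu$ from being weakly mixing
when $M$ is infinite.

\subsection{Generic functions and the case $r=\infty$}

We turn to the topological notion of typicality. Let $M_f$ denote the union of the
supports of the maximizing measures of $f$.

\begin{theorem}\label{thm:generic}
Let $1\le r<\infty$. For $f$ in a residual subset of $C^r(X)$, there are infinitely
many $N$ such that
\begin{equation}\label{eq:generic}
(\forall x,y\in M_f)\qquad\min_{1\le i\le N}d(T^ix,y)\le e^{-N/(2K)} .
\end{equation}
The same holds in $C^\infty(X)$ if $2K$ is replaced by any prescribed sequence
$\omega(N)\to\infty$.
\end{theorem}

The proof rests on a semicontinuity property.

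\begin{lemma}\label{lem:usc}
There is a set $\mathcal S'_r\subset\mathcal S_r$, dense in $C^r(X)$, with the
following property. If $f\in\mathcal S_r'$, $f_k\to f$ in $C^1$, $z_k\in M_{f_k}$
and $z_k\to z$, then $z\in M_f$.
\end{lemma}

\begin{proof}
Let $\mathcal S'_r$ consist of those $f\in\mathcal S_r$ such that, whenever
$\int\phi_{j,i}\,d\mu=0$, one has $\beta(f+t\phi_{j,i})=\beta(f)$ for some $t>0$. In
the notation of the proof of Lemma~\ref{lem:prev}, the condition
$\int\phi_{j,i}\,d\mu=0$ for $f+g$ implies that $t_{j,i}$ minimizes the convex
function $B$. The required property can then fail only if $t_{j,i}$ is the largest
minimizer of $B$, which has probability zero. So $f+g\in\mathcal S'_r$ almost surely,
for every $f$. Since $\mathbb P$ charges every neighbourhood of $0$, the set
$\mathcal S'_r$ is dense.

Let $f,f_k,z_k,z$ be as in the statement, and let $F=f-\beta(f)$. Almost all ergodic
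components of a maximizing measure are maximizing. After moving $z_k$ slightly, we
may therefore assume that it lies in the support of an ergodic maximizing measure of
$f_k$. Apply Lemma~\ref{lem:livsic}(b) to $f_k$ and let $k\to\infty$. For all
integers $a<b$ with $d(T^az,T^bz)<\delta_0$, we obtain
\begin{equation}\label{eq:limit}
\Big|\sum_{a\le i<b}F(T^iz)\Big|\le C\,d(T^az,T^bz).
\end{equation}

As $\Lambda$ is covered by finitely many sets of diameter less than $\delta_0$, the
forward and backward Birkhoff sums of $F$ at $z$ are bounded. The forward and
backward empirical measures of $z$ thus converge to the unique maximizing measure
$\mu$. In particular both half-orbits accumulate at a common point. So we can choose
$a<0<b$ with $\delta=d(T^az,T^bz)$ arbitrarily small.

Suppose that $z\notin M_f$. Pick $\phi=\phi_{j,i}$ with $\phi(z)>0$ and with support
disjoint from $M_f$, and $t>0$ with $\beta(f+t\phi)=\beta(f)$.
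Lemma~\ref{lem:livsic}(a), applied to $f+t\phi$, gives
$\sum_{a\le i<b}(F+t\phi)(T^iz)\le C\delta$. Together with \eqref{eq:limit}, this
yields $t\phi(z)\le C\delta$ for arbitrarily small $\delta$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Let $f\in\mathcal S'_r$ and let $N$ be so large that \eqref{eq:main} holds. By
Lemma~\ref{lem:usc} and the uniform continuity of $T,\dots,T^N$, all functions in
some $C^1$ neighbourhood of $f$ satisfy \eqref{eq:generic} for this $N$. Hence, for
each $m$, the functions that satisfy \eqref{eq:generic} for some $N\ge m$ contain an
open dense subset of $C^r(X)$. It remains to intersect over $m$.

For $r=\infty$, approximate a given smooth function in $C^k$, for an arbitrary $k$, by
some $f\in\mathcal S'_k$. Choose a large $N\ge m$ with $\omega(N)\ge2K(T,\Lambda,k)$.
The $C^1$ neighbourhood above contains smooth functions that are arbitrarily close to
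$f$ in $C^k$. This gives an open dense subset of $C^\infty(X)$ for each $m$, and we
conclude in the same way.
\end{proof}

\section{Illustration with a substitution}

The Fibonacci subshift is linearly recurrent, but its letters have irrational
frequencies. It is therefore excluded by Theorem~\ref{thm:main}, as are all Sturmian
subshifts. One might hope that \eqref{eq:F} excludes every infinite subshift. The
substitution
\[
\zeta(a)=aabb,\qquad\zeta(b)=abab
\]
shows that this is not so. Its subshift is minimal, since $\zeta$ is primitive. It is
infinite, since the \emph{$k$-blocks} $\zeta^k(a)$ and $\zeta^k(b)$ are different and
have the common prefix $\zeta^{k-1}(a)$, which produces arbitrarily long words with two
right extensions.

By Moss\'e's recognizability theorem \cite{Mosse}, the decomposition of a sequence of the
subshift into $1$-blocks can be read from windows of bounded length. By iteration, the
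decomposition into $k$-blocks can be read from windows of length $O(4^k)$. So there is a
constant $c$ such that every cycle of $\Gamma_m$, for $m\ge c\,4^k$, spells a
concatenation of $k$-blocks.

Let $|w|\le4^{k-2}$. In such a concatenation each $(k-1)$-block is followed by
$\zeta^{k-2}(a)$. The number of occurrences of $w$ that start in a $(k-1)$-block thus
depends only on the type of that block. Both $k$-blocks contain two $(k-1)$-blocks of each
type. Hence all these cycles give $w$ the same frequency, and \eqref{eq:F} holds for any
integer $R\ge64c$.

We do not claim that this subshift carries the maximizing measure of a non-negligible set
of smooth functions. The example only shows that a proof of typical periodicity in $C^r$
must use more than property \eqref{eq:F}.

\end{document}
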